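\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Der}{Der}

\title{Kodaira Dimension of the Moduli Space of Polynomials with a Marked Periodic Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Kodaira dimension of the moduli space of degree-$d$ polynomials with a marked point of period $n$, for all $d$ and $n$. This space is known to be rational for $n\leq d+1$. We prove that it is of general type for every $n\geq d+2$, which answers a question of Ingram. For $d\geq3$ we construct holomorphic top forms from Vandermonde determinants of the cycle and show that they define a birational map. Their regularity at the boundary follows from a non-Archimedean form of infinitesimal Thurston rigidity.
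\end{abstract}

\section{Introduction}

Let $d\geq2$ and $n\geq1$ be integers. We write $\cP_d(n)$ for the moduli space of pairs $(f,x)$ up to affine conjugation, where $f$ is a complex polynomial of degree $d$ and $x\in\CC$ has exact period $n$ under $f$. It is an irreducible variety of dimension $d-1$ defined over $\QQ$. The uniform boundedness conjecture (\cite{MS}) predicts that it has no point over a given number field once $n$ is large.

A short cycle can be prescribed by Lagrange interpolation, and so $\cP_d(n)$ is rational for $n\leq d+1$ (\cite[Theorem 4]{Ingram}). In 2009, Ingram asked what happens beyond this range (\cite[Question 2]{Ingram}). Is $\cP_d(n)$ rational only for $n\leq d+1$? Is there a number $M(d)$ such that $\cP_d(n)$ is of general type for all $n\geq M(d)$? If so, what is the least such number? For rational maps, the analogue of the second question is part of a conjecture of Doyle and Silverman (\cite[Conjecture 10.6]{DS}).

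For $d=2$ these spaces are curves, and the genus formula answers all three questions (\cite{Bousch}, \cite{Morton}). Growth of the genus and gonality is also known for dynatomic curves over other one-parameter families (\cite{DP}, \cite{JX}). In dimension two, the space of quadratic rational maps with a point of period six is of general type (\cite{BCE}), and the other unions of cycles on six points are treated in \cite{Diaz}. These results on surfaces are obtained from explicit equations by resolving their singularities. We know of no earlier proof that $\cP_d(n)$ is of general type for any pair $(d,n)$ with $d\geq3$.

We answer all three questions in every degree. The least number is $M(d)=d+2$.

\begin{theorem}[Theorem \ref{thm:birational}, Corollary \ref{cor:main}]
The variety $\cP_d(n)$ is rational if $n\leq d+1$ and of general type if $n\geq d+2$. If $d\geq3$ and $n\geq d+2$, then the canonical map of any smooth projective model of $\cP_d(n)$ is birational onto its image.
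\end{theorem}

Special polynomials can have more rational preperiodic points than interpolation provides (\cite{DH}). For cycles, the theorem gives the following conditional restriction on such examples.

\begin{corollary}[Corollary \ref{cor:lang}]
Assume the Bombieri--Lang conjecture, and let $F$ be a number field. Then the $F$-rational points of $\cP_d(n)$ are Zariski dense if and only if $n\leq d+1$.
\end{corollary}

The canonical forms are explicit. Let $x=(x_i)_{i\in\ZZ/n}$ be the marked cycle and $\lambda=\prod_i f'(x_i)$ its multiplier. We call a polynomial $\varphi$ in $n$ variables \emph{admissible} if it is a linear combination of Vandermonde determinants in $d$ of the variables, and vanishes on all sequences whose period is a proper divisor of $n$. For vector fields $D_1,\ldots,D_{d-1}$ on $\cP_d(n)$, put
\[
\omega_\varphi(D_1,\ldots,D_{d-1})
=\frac{\varphi(x)}{1-\lambda}\det\bigl(1-f',\ f-zf',\ D_1f,\ldots,D_{d-1}f\bigr),
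\]
where the determinant is taken in the basis $1,z,\ldots,z^d$.

\begin{theorem}[Theorem \ref{thm:regular}]
Let $d\geq3$ and $n\geq d+2$. If $\varphi$ is admissible, then $\omega_\varphi$ is holomorphic on every smooth projective model of $\cP_d(n)$.
\end{theorem}

We do not resolve the singularities of a compactification. Instead, we estimate $\omega_\varphi$ at every divisorial valuation, as in the theory of weight functions and K\"ahler seminorms (\cite{MN}, \cite{Temkin}). Such a valuation turns $(f,x)$ into a dynamical system over a non-Archimedean field.

The dynamical ingredient concerns the pushforward $f_*$ of quadratic differentials. Over $\CC$, injectivity of $1-f_*$ is the infinitesimal form of Thurston rigidity (\cite{DoHu}, \cite{Epstein}), and it implies the smoothness of dynatomic curves (\cite{BT}). Over a valued field we need a statement about norms. The norm below is defined in Section \ref{sec:discs}.

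\begin{theorem}[Theorem \ref{thm:isometry}]
Let $f$ be a polynomial of degree at least two over a non-Archimedean field of residue characteristic zero. Let $q$ be a quadratic differential on $\PP^1$ whose poles are simple and lie in the union of one cycle of $f$ and $\infty$. Then
\[ \norm{f_*q}\leq\norm{q}=\norm{q-f_*q}. \]
\end{theorem}

This bounds $\omega_\varphi$ in terms of the mutual distances of the points $x_i$ alone, and the rest of the regularity proof is combinatorial. The argument is specific to polynomials, and we make no claim about the conjecture for rational maps.

The sections are arranged as follows.
Section \ref{sec:prelim} fixes notation for the moduli space, for discs, and for finite ultrametric sets.
Section \ref{sec:rigidity} proves the theorem on quadratic differentials.
Section \ref{sec:lipschitz} deduces a determinant estimate for deformations of a cycle.
Section \ref{sec:vandermonde} compares this estimate with Vandermonde determinants.
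Section \ref{sec:forms} constructs the canonical forms and proves the main theorem.
Section \ref{sec:examples} works out two degenerations in degree three.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Moduli Space}\label{sec:moduli}

For $n\geq2$, a unique affine conjugation moves the marked point to $0$ and its image to $1$. We therefore identify $\cP_d(n)$ with the reduced variety
\[
\left\{(f,(x_i)_{i\in\ZZ/n})\ \middle|\
\begin{aligned}
&\deg f=d,\quad f(x_i)=x_{i+1},\\
&x_0=0,\quad x_1=1,\quad x_i\neq x_j\ (i\neq j)
\end{aligned}\right\}.
\]
The definition in \cite{Ingram} uses formal periods and gives a birationally equivalent variety.

The $n$-th dynatomic polynomial of $z^d+c$ is irreducible in $\CC[c,z]$ (\cite{Bousch} for $d=2$; \cite{LS}, \cite{Morton} in general). The dynatomic polynomial of the universal monic polynomial of degree $d$ is monic in $z$ and specializes to it, so it is irreducible too. Since every polynomial is conjugate to a monic one, $\cP_d(n)$ is irreducible of dimension $d-1$. The map $z^d$ shows that the multiplier $\lambda$ is not identically $1$.

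\subsection{Discs and Reductions}\label{sec:discs}

Let $L$ be a complete, algebraically closed non-Archimedean field with $|L^\times|=\RR_{>0}$. We write $\cO_L$ for its valuation ring and assume that the residue field $\widetilde L$ has characteristic zero. Every non-Archimedean field of residue characteristic zero embeds isometrically in such a field. The elementary facts on discs used below can be found in \cite{Benedetto}.

A \emph{disc} is a set $B=D(a,r)=\{z\in L\mid |z-a|\leq r\}$ with $r>0$. A \emph{coordinate} $u$ on $B$ is given by $z=a+cu$ with $|c|=r$. The fibers of the reduction of $u$ are the \emph{residue classes} of $B$. If a polynomial in $\cO_L[u]$ has nonzero reduction, then its number of roots in a residue class is the order of vanishing of the reduction there.

A nonconstant polynomial $f=\sum_j c_j(z-a)^j$ satisfies
\begin{equation}\label{eq:image}
f(D(a,r))=D\Bigl(f(a),\ \max_{j\geq1}|c_j|r^j\Bigr).
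\end{equation}
In coordinates on $B$ and $f(B)$, it has integral coefficients and a nonconstant reduction $f_B\in\widetilde L[u]$. The degree of $f_B$ is the largest $j$ attaining the maximum in \eqref{eq:image}. For each disc $B'$, the discs $B$ with $f(B)=B'$ are finite in number and partition $f^{-1}(B')$.

We identify $q\in L(z)$ with the quadratic differential $q(z)\,dz^2$. We write $\deg q$ for the degree of the numerator minus that of the denominator. Thus $q\,dz^2$ has at most a simple pole at $\infty$ exactly when $\deg q\leq-3$. Let $\norm{q}_B$ be the Gauss norm of $c^2q(a+cu)\in L(u)$, and put
\[ \norm{q}:=\sup_B\norm{q}_B. \]
We have $\norm{q}_B=r^2|q(z)|$ for all $z\in B$ outside finitely many residue classes. If $\norm{q}_B\leq1$, we write $q_B\in\widetilde L(u)$ for the reduction of $c^2q(a+cu)$. It is nonzero exactly when $\norm{q}_B=1$.

For $q=\gamma\prod_j(z-b_j)^{m_j}$, we have
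\begin{equation}\label{eq:slopes}
\log\norm{q}_{D(a,e^s)}=2s+\log|\gamma|+\sum_j m_j\max(s,\log|a-b_j|).
\end{equation}
This is a continuous piecewise-linear function of $s$. At a disc $B$ with $\norm{q}_B=1$, its right slope is $2+\deg q_B$. Its left slope is $2+\ord_{\bar a}q_B$, where $\bar a$ is the residue class of $a$.

The pushforward by $f$ is
\[ (f_*q)(w):=\sum_{f(z)=w}\frac{q(z)}{f'(z)^2}. \]

\begin{lemma}\label{lem:push}
Let $B'$ be a disc, and suppose that $\norm{q}_B\leq1$ whenever $f(B)=B'$. Then $\norm{f_*q}_{B'}\leq1$ and
\[ (f_*q)_{B'}=\sum_{f(B)=B'}(f_B)_*q_B. \]
\end{lemma}
\begin{proof}
Use coordinates on $B'$ and on each $B$, and take $w$ in a general residue class $\bar w$ of $B'$. Since $\widetilde L$ has characteristic zero, the roots of $f_B-\bar w$ are simple. The preimages of $w$ in $B$ reduce bijectively to these roots, and their residue classes contain no zero or pole of $q$. Hence every term of the sum defining $f_*q$ at $w$ is integral in these coordinates, and reduces to the corresponding term of $((f_B)_*q_B)(\bar w)$.
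\end{proof}

\subsection{Finite Ultrametric Sets}

Let $S\subset L$ have $m+1$ elements. For $1\leq k\leq m$, let $\rho_k(S)$ be the largest $t$ such that $S$ contains $k+1$ points at mutual distances at least $t$. We put
\[
H(S):=\prod_{k=1}^m\rho_k(S),\qquad
v(S):=\prod_{\{x,y\}\subset S,\ x\neq y}|x-y|.
\]
Empty products are equal to $1$.

\begin{lemma}\label{lem:order}
Order $S$ arbitrarily as $s_0,\ldots,s_m$, and put $r_j:=\min_{i<j}|s_j-s_i|$. Then $r_1,\ldots,r_m$ is a permutation of $\rho_1(S),\ldots,\rho_m(S)$. In particular, $H(S)=\prod_j r_j$.
\end{lemma}
\begin{proof}
For $t>0$, let $N$ be the number of classes of the equivalence relation $|x-y|<t$ on $S$. We have $r_j\geq t$ exactly when $s_j$ is the first point of its class, which happens for $N-1$ indices $j\geq1$. We have $\rho_k(S)\geq t$ exactly when $k\leq N-1$.
\end{proof}

\section{Quadratic Differentials along a Cycle}\label{sec:rigidity}

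\subsection{Invariant Differentials over the Residue Field}

The following is a special case of Epstein's extension of Thurston's contraction argument (\cite{Epstein}; see also \cite{BT}). We include the short proof.

\begin{lemma}\label{lem:complex}
Let $G\in\widetilde L[u]$ have degree at least two, and let $q\in\widetilde L(u)$ satisfy $G_*q=q$. Suppose that every finite pole $p$ of $q$ is fixed by $G$ and has order at most two, and that $G'(p)=1$ if the order is two. Then $q=0$.
\end{lemma}
\begin{proof}
The data are defined over a finitely generated field of characteristic zero, so we may work over $\CC$. Take a large open Euclidean disc $U$ which contains the finite poles and the closure of $G^{-1}(U)$. Let $N_\epsilon$ be the union of the Euclidean discs of radius $\epsilon$ about the finite double poles. For small $\epsilon$, it lies in $G^{-1}(U)$. Since $G'(p)=1$ at these poles, there is $C>0$ such that $G(N_{\epsilon'})\subset N_\epsilon$ for $\epsilon'=\epsilon-C\epsilon^2$. The triangle inequality and a change of variables give
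\[
\int_{U\setminus N_\epsilon}|q|=\int_{U\setminus N_\epsilon}|G_*q|
\leq\int_{G^{-1}(U)\setminus N_{\epsilon'}}|q|,
\]
where the integrals are taken with respect to area and are finite. Therefore
\[
\int_{U\setminus G^{-1}(U)}|q|\leq\int_{N_\epsilon\setminus N_{\epsilon'}}|q|=O(\epsilon).
\]
Letting $\epsilon\to0$ shows that $q$ vanishes on an open set.
\end{proof}

\subsection{The Isometry Theorem}

\begin{theorem}\label{thm:isometry}
Let $f\in L[z]$ have degree at least two, and let $X\subset L$ be a cycle of $f$. Let $q\in L(z)$ have at most simple poles, all in $X$, and satisfy $\deg q\leq-3$. Then
\[ \norm{f_*q}\leq\norm{q}=\norm{q-f_*q}. \]
\end{theorem}
\begin{proof}
Put $n=\#X$, and assume $q\neq0$. By \eqref{eq:slopes}, $\norm{q}_{D(x,r)}$ tends to zero as $r\to0$ and as $r\to\infty$, for each $x\in X$. If a disc is disjoint from $X$, then enlarging it strictly increases the norm until it meets $X$. Thus $\norm{q}$ is attained, and only at discs meeting $X$. Scale $q$ so that $\norm{q}=1$, and put
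\[ \cS:=\{B\mid\norm{q}_B=1\}. \]
Lemma \ref{lem:push} gives $\norm{f_*q}\leq1$, and hence $\norm{q-f_*q}\leq1$. Suppose that the last inequality is strict. Then
\begin{equation}\label{eq:invariant}
q_{B'}=\sum_{f(B)=B'}(f_B)_*q_B\qquad\text{for every disc }B'.
\end{equation}

We first find a periodic disc in $\cS$. By \eqref{eq:invariant}, there are $B_0,B_1,\ldots\in\cS$ with $f(B_{j+1})=B_j$. The nonempty finite sets $f^j(X\cap B_j)$ decrease with $j$, so they have a common point $x$. As $f^n$ is the identity on $X$, we can write $B_{jn}=D(x,e^{s_j})$. By \eqref{eq:image}, $f^n$ maps $D(x,e^s)$ onto $D(x,e^{h(s)})$ for a continuous strictly increasing function $h$. Since $h(s_{j+1})=s_j$, the sequence $(s_j)$ is monotone. It lies in the compact set $\{s\mid D(x,e^s)\in\cS\}$, so it converges to a fixed point of $h$ in that set. Consequently there is a largest disc $B\in\cS$ with $x\in B$ and $f^n(B)=B$.

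Let $\ell$ be the period of $B$ under $f$. Using one coordinate $u$ on $B$, put
\[ F:=(f^\ell)_B,\qquad G:=(f^n)_B=F^{n/\ell}. \]
The numbers $\#(X\cap f^j(B))$ are nondecreasing and periodic in $j$, hence constant. Since $f$ is bijective on $X$, the disc $f^j(B)$ is therefore the only disc over $f^{j+1}(B)$ which meets $X$. Applying \eqref{eq:invariant} along the orbit of $B$ gives
\[ F_*q_B=q_B\neq0. \]
The order of a finite pole of $q_B$ is at most the number of points of $X$ in the corresponding residue class. It is also at most two, because the left slopes of \eqref{eq:slopes} are nonnegative at a maximum.

Suppose that $\deg F\geq2$. Every finite pole of $q_B$ is fixed by $G$. The residue class of a double pole contains two fixed points of $f^n$, so this pole is a multiple root of $G(u)-u$. Lemma \ref{lem:complex} now gives $q_B=0$, a contradiction.

Suppose that $\deg F=1$. Then $h$ has right slope one at $B$, so all slightly larger discs are fixed by $f^n$. By the choice of $B$, they are not in $\cS$. The right slope of \eqref{eq:slopes} is thus negative, that is,
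\begin{equation}\label{eq:deg}
\deg q_B\leq-3.
\end{equation}
In particular, $q_B$ has at least two distinct finite poles. If $f^j(x)\in B$, then $B$ and $f^j(B)$ are nested, and $f^{jn}(B)=B$ forces them to be equal. Hence $X\cap B$ is a single cycle of $f^\ell$. Its reduction is a cycle of the affine map $F$, of some length $m\geq2$. We may therefore choose $u$ so that $F(u)=\alpha u$, where $\alpha$ is a primitive $m$-th root of unity. The reduced cycle is $\{\alpha^jb\}_{j\in\ZZ/m}$ for some $b\neq0$.

In this coordinate, $f^{\ell m}(u)=u+\delta(u)$ for a polynomial $\delta$ of Gauss norm $\epsilon<1$. For $y\in X\cap B$, induction on $j$ gives
\[ |f^{\ell mj}(y)-y-j\delta(y)|\leq\epsilon|\delta(y)|. \]
Taking $j=n$ and using $|n|=1$, we obtain $\delta(y)=0$. Thus $X\cap B$ has exactly $m$ points, in distinct residue classes, and
\[ q_B=\sum_{j\in\ZZ/m}\frac{\beta_j}{u-\alpha^jb} \]
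for some $\beta_j\in\widetilde L$. The equation $F_*q_B=q_B$ says that $\beta_{j+1}=\beta_j/\alpha$. The coefficient of $u^{-2}$ in the expansion of $q_B$ at infinity is then $\sum_j\beta_j\alpha^jb=m\beta_0b\neq0$. This contradicts \eqref{eq:deg}.
\end{proof}

\section{Lipschitz Deformations of a Cycle}\label{sec:lipschitz}

In this section, $f\in L[z]$ has degree $d$, and $X\subset\cO_L$ is a cycle of period $n\geq d+2$, diameter $1$, and multiplier $\lambda\neq1$. We regard the space $L[z]_{\leq d}$ of polynomials of degree at most $d$ as a subspace of $L^X$.

\subsection{The Lipschitz Lattice and Its Dual}

Put
\[ \Lambda:=\{\theta:X\to\cO_L\mid |\theta(x)-\theta(y)|\leq|x-y|\text{ for all }x,y\in X\}. \]
Order $X$ as $s_0,\ldots,s_{n-1}$, and define $r_j$ as in Lemma \ref{lem:order}. Put $e_0:=1$. For $j\geq1$, choose $c_j\in L$ with $|c_j|=r_j$, and let $e_j$ take the value $c_j$ where $|x-s_j|<r_j$ and the value $0$ elsewhere.

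\begin{lemma}\label{lem:basis}
The functions $e_0,\ldots,e_{n-1}$ form an $\cO_L$-basis of $\Lambda$, and $e_j(s_i)=0$ for $i<j$. In particular, the determinant of any $n$ elements of $\Lambda\subset L^X$ has absolute value at most $H(X)$.
\end{lemma}
\begin{proof}
The ultrametric inequality gives $e_j\in\Lambda$, and the vanishing follows from the definition of $r_j$. If $j\geq1$ and $\theta\in\Lambda$ vanishes at $s_0,\ldots,s_{j-1}$, then $|\theta(s_j)|\leq r_j$. We can therefore reduce any element of $\Lambda$ to zero by subtracting integral multiples of $e_0,e_1,\ldots$ in turn.
\end{proof}

For $\nu,\theta\in L^X$, put
\[ \langle\nu,\theta\rangle:=\sum_{x\in X}\nu(x)\theta(x),\qquad
q_\nu(z):=\sum_{x\in X}\frac{\nu(x)}{z-x}. \]

\begin{lemma}\label{lem:dual}
If $\langle\nu,1\rangle=0$, then $\norm{q_\nu}=\max_{\theta\in\Lambda}|\langle\nu,\theta\rangle|$.
\end{lemma}
\begin{proof}
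Let $B$ be a disc of radius $|c|$. For $z$ in a general residue class of $B$, we have $\norm{q_\nu}_B=|c^2q_\nu(z)|$ and $|z-x|\geq|c|$ for all $x\in X$. The function $x\mapsto c^2/(z-x)$ is then $1$-Lipschitz on $X$, so it differs by a constant from an element of $\Lambda$. This bounds $\norm{q_\nu}$ by the right-hand side.

Conversely, fix $j\geq1$. For $r$ slightly smaller than $r_j$, the coefficient of $(z-s_j)^{-1}$ in the Laurent expansion of $q_\nu$ on $|z-s_j|=r$ is $\langle\nu,e_j\rangle/c_j$. Hence $r\,|\langle\nu,e_j\rangle|/r_j\leq\norm{q_\nu}_{D(s_j,r)}$. Let $r\to r_j$ and apply Lemma \ref{lem:basis}.
\end{proof}

\subsection{The Determinant Estimate}

The equations $f(x_i)=x_{i+1}$ are linearized by the operator
\[ A:L^X\to L^X,\qquad A\theta:=\theta\circ f-f'\theta. \]
Its determinant is $\pm(1-\lambda)$, so it is invertible.

\begin{proposition}\label{prop:solve}
For every $\psi\in\Lambda$, there is $\theta\in\Lambda$ such that $A\theta-\psi\circ f\in L[z]_{\leq d}$.
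\end{proposition}
\begin{proof}
The image of $A\Lambda$ in $L^X/L[z]_{\leq d}$ is a finitely generated $\cO_L$-module which spans this space, so it is free of full rank. Suppose that it does not contain the class of $\psi\circ f$. Then one of its coordinate functionals gives $p\in L^X$ which annihilates $L[z]_{\leq d}$ and satisfies
\begin{equation}\label{eq:separate}
|\langle p,A\theta\rangle|\leq1<|\langle p,\psi\circ f\rangle|\qquad(\theta\in\Lambda).
\end{equation}
Define $\nu,\mu\in L^X$ by $\nu(x)=f'(x)p(x)$ and $\mu(f(x))=p(x)$. Then
\[ \langle p,A\theta\rangle=\langle\mu-\nu,\theta\rangle,\qquad
\langle p,\psi\circ f\rangle=\langle\mu,\psi\rangle. \]
Since $p$ annihilates $1$, $f'$ and $zf'$, we have $\langle\mu,1\rangle=\langle\nu,1\rangle=0$ and $\deg q_\nu\leq-3$. It also annihilates the polynomial $x\mapsto(f'(z)-f'(x))/(z-x)$, so $q_\nu=f'q_p$. The partial fraction expansion of $1/(w-f(x))$ in $x$ now gives
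\[
(f_*q_\nu)(w)=\sum_{x\in X}p(x)\sum_{f(z)=w}\frac{1}{f'(z)(z-x)}
=\sum_{x\in X}\frac{p(x)}{w-f(x)}=q_\mu(w).
\]
By Lemma \ref{lem:dual} and \eqref{eq:separate}, we obtain $\norm{q_\nu-f_*q_\nu}\leq1<\norm{f_*q_\nu}$. This contradicts Theorem \ref{thm:isometry}.
\end{proof}

\begin{proposition}\label{prop:det}
Let $\theta_0,\ldots,\theta_d\in\Lambda$, and suppose that $g_j:=A\theta_j$ lies in $L[z]_{\leq d}$ for each $j$. For every $I\subset X$ with $d+1$ elements, we have
\[ \frac{|\det(g_0,\ldots,g_d)|}{|1-\lambda|}\leq\frac{H(f(I))}{v(I)}, \]
where the determinant is taken in the basis $1,z,\ldots,z^d$.
\end{proposition}
\begin{proof}
We may assume that $g_0,\ldots,g_d$ is a basis of $L[z]_{\leq d}$. Order $X$ so that $f(I)$ comes first. By Proposition \ref{prop:solve}, for $d<j<n$ there is $\theta_j\in\Lambda$ with $A\theta_j\equiv e_j\circ f$ modulo $L[z]_{\leq d}$. Write $\det_X$ for the determinant on $L^X$. Column operations give
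\[
|1-\lambda|\,|{\det}_X(\theta_0,\ldots,\theta_{n-1})|
=|{\det}_X(g_0,\ldots,g_d,\ e_{d+1}\circ f,\ldots,e_{n-1}\circ f)|.
\]
The functions $e_j\circ f$ with $j>d$ vanish on $I$, so the matrix on the right is block triangular. The block on $I$ contributes $|\det(g_0,\ldots,g_d)|\,v(I)$. The block on $X\setminus I$ is triangular and contributes $\prod_{j>d}r_j=H(X)/H(f(I))$. The left-hand side is at most $|1-\lambda|H(X)$ by Lemma \ref{lem:basis}, and the assertion follows.
\end{proof}

\section{Vandermonde Determinants and the Cyclic Shift}\label{sec:vandermonde}

In this section, $d\geq3$ and $n\geq d+2$. Let $x=(x_i)_{i\in\ZZ/n}$ be distinct points of $L$ forming a set $X$ of diameter $1$, and let $\sigma(x_i):=x_{i+1}$. We say that $X$ is \emph{equidistant} if all its mutual distances are $1$.

\subsection{Fekete Sets}

A subset of $X$ is a \emph{Fekete set} if it maximizes $v$ among the subsets of the same cardinality. Let $V_k$ be this maximum for $k+1$ points, with $V_{-1}=V_0=1$, and put
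\[ T_k:=V_k/V_{k-1},\qquad \rho_k:=\rho_k(X),\qquad H_k:=\rho_1\cdots\rho_k. \]
The numbers $T_k$ are the absolute values of Bhargava's factorials of $X$ (\cite{Bhargava}), and the extension property in Lemma \ref{lem:exchange} is known (\cite{Bhargava}, \cite{GP}). We prove the two facts that we need.

\begin{lemma}\label{lem:monotone}
The sequence $T_k/H_k$ $(0\leq k<\#X)$ is nondecreasing and starts at $1$. The same holds for any nonempty finite subset of $L$ in place of $X$.
\end{lemma}
\begin{proof}
Let $J$ be a Fekete set with $k\geq1$ elements. Among $k+1$ points at mutual distances at least $\rho_k$, some point $a$ has distance at least $\rho_k$ from $J$. Let $y\in J$ be nearest to $a$. Then $|a-y'|\geq|y-y'|$ for all $y'\in J$, so
\[ T_k\geq\frac{v(J\cup\{a\})}{v(J)}\geq\rho_k\frac{v(J)}{v(J\setminus\{y\})}\geq\rho_kT_{k-1}.\qedhere \]
\end{proof}

For $y\in I\subset X$, put $w_I(y):=v(I)/v(I\setminus\{y\})=\prod_{y'\in I\setminus\{y\}}|y-y'|$.

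\begin{lemma}\label{lem:exchange}
Every $I\subset X$ with $d+1$ elements contains a point $y$ with $w_I(y)\leq T_d$. Every Fekete set with $d$ elements lies in a Fekete set with $d+1$ elements.
\end{lemma}
\begin{proof}
Let $J$ be a Fekete set with $d$ elements, and put $P(z)=\prod_{a\in J}(z-a)$. Comparing leading coefficients in the Lagrange formula gives
\[ 1=\sum_{y\in I}\frac{P(y)}{\prod_{y'\in I\setminus\{y\}}(y-y')}. \]
Hence some $y\in I\setminus J$ satisfies $w_I(y)\leq|P(y)|=v(J\cup\{y\})/V_{d-1}\leq T_d$. If we take $I$ to be a Fekete set, then $w_I(y)\geq T_d$, so $J\cup\{y\}$ is a Fekete set.
\end{proof}

Put $\rho:=\rho_d$, and call the classes of the relation $|y-y'|\leq\rho$ on $X$ \emph{clusters}. By the definition of $\rho$, there are at most $d$ clusters. A subset $I$ with $d+1$ elements satisfies $\rho_k(I)\leq\rho_k$ for all $k\leq d$, and hence
\begin{equation}\label{eq:HT}
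H(I)\leq H_d\leq T_d.
\end{equation}
We call $I$ \emph{spread} if $H(I)=H_d$, that is, if $\rho_k(I)=\rho_k$ for all $k\leq d$. Counting classes as in Lemma \ref{lem:order} shows that $I$ is spread if and only if its mutual distances are at least $\rho$ and it meets every cluster.

\subsection{The Case of Equality}

\begin{proposition}\label{prop:dichotomy}
If $X$ is not equidistant, then at least one of the following holds.
\begin{enumerate}
\item[(a)] Some Fekete set $I$ with $d+1$ elements satisfies $H(\sigma I)<T_d$.
\item[(b)] There is a divisor $\ell<n$ of $n$ such that $|x_i-x_j|<|x_i-x_k|$ whenever $i\equiv j\not\equiv k\pmod\ell$, and the indices of every Fekete set with $d$ elements are distinct modulo $\ell$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that (a) fails. By \eqref{eq:HT}, we have $T_d=H_d$, and $\sigma$ sends each Fekete set with $d+1$ elements to a spread set. Lemma \ref{lem:monotone} gives $T_k=H_k$ for all $k\leq d$, so $V_d=H_1\cdots H_d$. The same lemma, applied to a spread set $I$ in place of $X$, gives $v(I)\geq H_1\cdots H_d$. Thus every spread set is a Fekete set. Since $\sigma$ is injective, these two finite families coincide and are permuted by $\sigma$. By Lemma \ref{lem:exchange}, every Fekete set with $d$ elements lies in a spread set.

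Two distinct points lie in a common spread set if and only if their distance is at least $\rho$. Indeed, given such a pair, first add one point from each cluster that it misses. This gives at most $d+1$ points. We can then complete the set, because the relation $|y-y'|<\rho$ has at least $d+1$ classes. It follows that this relation is $\sigma$-invariant. It is therefore congruence of the indices modulo a divisor $\ell$ of $n$. If $\ell<n$, then (b) holds.

We may now assume that all mutual distances in $X$ are at least $\rho$. Then $\rho<1$, there are at least two clusters, and the spread sets are the $(d+1)$-element sets meeting every cluster. A cluster with one point would lie in every spread set. By transitivity of $\sigma$, so would every point of $X$, contrary to $n\geq d+2$. Hence each cluster has at least two points.

Let a spread set $I$ contain two points $y',y''$ of one cluster, and let $y\in I$ lie outside that cluster. Apply Lemma \ref{lem:order} to an ordering of $I$ which begins with $y,y',y''$. Each $r_j$ is at most $|s_j-y|$, and $r_2=\rho<|y''-y|$. Thus
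\begin{equation}\label{eq:outside}
w_I(y)>H(I)=T_d.
\end{equation}
If there were fewer than $d$ clusters, some spread set $I$ would contain two points from each of two clusters. Then \eqref{eq:outside} would hold for all $y\in I$, contrary to Lemma \ref{lem:exchange}. So there are exactly $d$ clusters. Call a set containing exactly one point of each cluster a \emph{transversal}. A Fekete set with $d$ elements has the form $I\setminus\{y\}$ with $I$ spread and $w_I(y)=T_d$. By \eqref{eq:outside}, it is a transversal.

Finally, a $d$-element set $J$ is a transversal if and only if $J\cup\{y\}$ is spread for every $y\in X\setminus J$. For if $J$ has the latter property and misses a cluster, then it contains all the other clusters, and $d\geq2(d-1)$, contrary to $d\geq3$. Thus $\sigma$ permutes the transversals. Two distinct points lie in a common transversal exactly when their clusters differ, so $\sigma$ permutes the clusters. Hence $d$ divides $n$, the clusters are the congruence classes modulo $d$, and (b) holds with $\ell=d$.
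\end{proof}

\begin{definition}\label{def:admissible}
For a $d$-element subset $J$ of $\ZZ/n=\{0,\ldots,n-1\}$, put
\[ \Delta_J(t):=\prod_{i,j\in J,\ i<j}(t_j-t_i). \]
A $\CC$-linear combination $\varphi$ of the $\Delta_J$ is \emph{admissible} if, for every divisor $\ell<n$ of $n$, it vanishes on the subspace defined by $t_{i+\ell}=t_i$ for all $i$.
\end{definition}

\begin{corollary}\label{cor:strict}
Suppose that $L$ contains $\CC$ with the trivial absolute value, and let $\varphi$ be admissible. There is $I\subset X$ with $d+1$ elements such that
\[ |\varphi(x)|\,H(\sigma I)\leq v(I), \]
with strict inequality if $X$ is not equidistant.
\end{corollary}
\begin{proof}
We have $|\varphi(x)|\leq V_{d-1}$. A Fekete set $I$ with $d+1$ elements satisfies $v(I)=V_{d-1}T_d$ and $H(\sigma I)\leq T_d$. This gives the inequality, and it is strict in case (a) of Proposition \ref{prop:dichotomy}.

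In case (b), we show that $|\varphi(x)|<V_{d-1}$. Put $x'_i:=x_{\bar\imath}$, where $\bar\imath\in\{0,\ldots,\ell-1\}$ is the residue of $i$ modulo $\ell$. Since $\varphi(x')=0$, it suffices to prove
\[ |\Delta_J(x)-\Delta_J(x')|<V_{d-1}\qquad\text{for all }J. \]
If the elements of $J$ are distinct modulo $\ell$, then passing from $x$ to $x'$ changes each factor of $\Delta_J$ by a term of strictly smaller absolute value. The difference is thus smaller than $|\Delta_J(x)|\leq V_{d-1}$. Otherwise $\Delta_J(x')=0$, and $|\Delta_J(x)|<V_{d-1}$ because $J$ does not index a Fekete set.
\end{proof}

\section{Canonical Forms}\label{sec:forms}

Until Section \ref{sec:kodaira}, we assume $d\geq3$ and $n\geq d+2$. Let $K$ be the function field of $\cP_d(n)$ over $\CC$, and let $(f,x)$ be the universal pair over $K$. By interpolation, the $x_i$ generate $K$.

\subsection{Construction and Regularity}

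For $D\in\Der_\CC(K)$, let $Df\in K[z]_{\leq d}$ be obtained by differentiating the coefficients, and let $Dx$ be the function $x_i\mapsto Dx_i$ on the cycle $X$. Differentiating $f(x_i)=x_{i+1}$ gives
\begin{equation}\label{eq:linearized}
A(Dx)=Df|_X.
\end{equation}
For $\xi\in K[z]_{\leq1}$, we regard $A\xi=\xi\circ f-f'\xi$ as an element of $K[z]_{\leq d}$. For an admissible $\varphi$, the formula
\begin{equation}\label{eq:omega}
\omega_\varphi(D_1,\ldots,D_{d-1}):=\frac{\varphi(x)}{1-\lambda}\det(A1,Az,D_1f,\ldots,D_{d-1}f)
\end{equation}
is alternating and $K$-multilinear in the $D_j$. It thus defines a rational top form on $\cP_d(n)$.

\begin{lemma}\label{lem:conjugation}
The right-hand side of \eqref{eq:omega} is unchanged if $(f,x)$ is replaced by an affine conjugate over $K$. Moreover, $\omega_\varphi\neq0$ if $\varphi(x)\neq0$.
\end{lemma}
\begin{proof}
Let $\gamma(z)=az+b$ with $a\in K^\times$ and $b\in K$. Put $\hat f=\gamma\circ f\circ\gamma^{-1}$, with associated operator $\hat A$, and put $\gamma_*g=a\cdot g\circ\gamma^{-1}$ for a polynomial $g$. We have $\hat A\gamma_*=\gamma_*A$ on $K[z]_{\leq1}$. Differentiating $\hat f\circ\gamma=\gamma\circ f$ gives
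\[ D\hat f=\gamma_*(Df+A\xi),\qquad \xi=\frac{(Da)z+Db}{a}. \]
The term $A\xi$ does not affect the determinant. The map $\gamma_*$ has determinant $a^{1-d(d-1)/2}$ on $K[z]_{\leq d}$ and determinant $a$ on $K[z]_{\leq1}$. Hence the determinant in \eqref{eq:omega} is multiplied by $a^{-d(d-1)/2}$. The factor $\varphi(x)$ is multiplied by $a^{d(d-1)/2}$, and $\lambda$ is unchanged.

For the second assertion, take a basis $D_1,\ldots,D_{d-1}$ of $\Der_\CC(K)$. By \eqref{eq:linearized} and the invertibility of $A$, a linear relation among the columns has the form $\xi|_X+Dx=0$ with $\xi\in K[z]_{\leq1}$ and $D\in\Der_\CC(K)$. Evaluating at $x_0=0$ and $x_1=1$ gives $\xi=0$. Then $D=0$, since the $x_i$ generate $K$.
\end{proof}

\begin{theorem}\label{thm:regular}
If $\varphi$ is admissible, then $\omega_\varphi$ is holomorphic on every smooth projective model $Y$ of $\cP_d(n)$.
\end{theorem}
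\begin{proof}
Let $\cO\subset K$ be the local ring of a prime divisor of $Y$. Give $K$ the corresponding absolute value, which is trivial on $\CC$, and embed it in a field $L$ as in Section \ref{sec:discs}. By Lemma \ref{lem:conjugation}, we may move two points of $X$ at maximal distance to $0$ and $1$. Then $X\subset\cO$ has diameter $1$, and $1,z\in\Lambda$.

Suppose that derivations $D_1,\ldots,D_{d-1}$ satisfy $D_jx\in\Lambda$. By \eqref{eq:linearized}, Proposition \ref{prop:det} applies to $1,z,D_1x,\ldots,D_{d-1}x$. With the set $I$ of Corollary \ref{cor:strict}, it gives
\begin{equation}\label{eq:bound}
|\omega_\varphi(D_1,\ldots,D_{d-1})|\leq\frac{|\varphi(x)|\,H(f(I))}{v(I)}\leq1.
\end{equation}
The last inequality is strict if $X$ is not equidistant.

Choose $y_1,\ldots,y_{d-1}\in\cO$ such that $y_1$ is a uniformizer and the $dy_j$ form a basis of $\Omega_{\cO/\CC}$. The dual derivations $\partial_j$ preserve $\cO$. Write $\omega_\varphi=R\,dy_1\wedge\cdots\wedge dy_{d-1}$. We must show that $R\in\cO$.

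If $X$ is equidistant, then $\Lambda=\cO_L^X$ contains each $\partial_jx$, and \eqref{eq:bound} gives $|R|\leq1$. Otherwise, put $D_1=y_1\partial_1$ and $D_j=\partial_j$ for $j\geq2$. Writing $g\in K^\times$ as a unit times a power of $y_1$ shows that $|D_jg|\leq|g|$. Applied to the $x_i$ and their differences, this gives $D_jx\in\Lambda$. The strict form of \eqref{eq:bound} now reads $|y_1R|<1$. As $y_1$ is a uniformizer, we obtain $R\in\cO$.
\end{proof}

\subsection{The Canonical Map}

The $\Delta_J(x)$ are the Pl\"ucker coordinates of the $d$-dimensional subspace
\[ U(x):=\{(g(x_i))_{i\in\ZZ/n}\mid\deg g\leq d-1\}. \]
We recover $x$ from this subspace by means of rational normal curves, as in Kapranov's description of $M_{0,n}$ (\cite{Kapranov}).

\begin{lemma}\label{lem:veronese}
The morphism $U:\cP_d(n)\to\operatorname{Gr}(d,n)$ is injective on complex points.
\end{lemma}
\begin{proof}
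Put $\kappa(z)=(1,z,\ldots,z^{d-1})$. If two marked cycles satisfy $U(x)=U(x')$, there is $g\in\operatorname{GL}_d(\CC)$ with $g\kappa(x_i)=\kappa(x'_i)$ for all $i$. A unique rational normal curve passes through $d+2$ points of $\PP^{d-1}$ in general position (\cite[Theorem 1.18]{Harris}). Since $n\geq d+2$, the map $g$ preserves the curve parametrized by $\kappa$. Hence
\[ g\kappa(z)=(cz+e)^{d-1}\kappa\Bigl(\frac{az+b}{cz+e}\Bigr) \]
for some $a,b,c,e\in\CC$ with $ae\neq bc$. The first coordinate equals $1$ at all the $x_i$, so $c=0$. Thus $x'$ is the image of $x$ under an affine map fixing $0$ and $1$. We obtain $x=x'$, and the cycle determines the polynomial.
\end{proof}

\begin{theorem}\label{thm:birational}
The ratios of the nonzero forms $\omega_\varphi$, with $\varphi$ admissible, generate $K$. In particular, the canonical map of any smooth projective model of $\cP_d(n)$ is birational onto its image.
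\end{theorem}
\begin{proof}
Let $\zeta$ be a primitive $n$-th root of unity, and consider the $d\times n$ matrix
\[ M(t):=\Bigl(\sum_{i\in\ZZ/n}\zeta^{ik}t_i^a\Bigr)_{0\leq a<d,\ k\in\ZZ/n}. \]
The row space of $M(x)$ is the image of $U(x)$ under a constant invertible matrix. By the Cauchy--Binet formula, each maximal minor of $M(t)$ is a linear combination of the $\Delta_J$. The columns $k=1$ and $k=-1$ vanish on every sequence whose period is a proper divisor of $n$. Thus every maximal minor containing at least one of these two columns is admissible.

We claim that these two columns of $M(x)$ are linearly independent over $K$. Independence is an open condition and is preserved by affine conjugation, so one complex example suffices. Put $P(z)=z(z-1)\cdots(z-d+1)$. By the implicit function theorem, for small $\epsilon\neq0$ the equations $P(t_i)=\epsilon t_{i+1}$ have a solution near $t^0=(1,2,0,\ldots,0)$. It is a cycle of $P/\epsilon$, and its period is exactly $n$ because only $t_0$ is near $1$. The minor of $M(t^0)$ with rows $a=1,2$ and columns $k=1,-1$ is
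\[ (1+2\zeta)(1+4\zeta^{-1})-(1+2\zeta^{-1})(1+4\zeta)=2(\zeta^{-1}-\zeta)\neq0. \]
This proves the claim.

Since $M(x)$ has rank $d$, it has an invertible $d\times d$ submatrix $M_0$ containing both columns. By Cramer's rule, each nonzero entry of $M_0^{-1}M(x)$ is, up to sign, a maximal minor which differs from $\det M_0$ in at most one column, divided by $\det M_0$. Both minors contain one of the columns $k=\pm1$. The entry therefore has the form $\varphi(x)/\varphi_0(x)=\omega_\varphi/\omega_{\varphi_0}$ with $\varphi$ and $\varphi_0$ admissible. These entries are the coordinates of $U(x)$ in an affine chart of the Grassmannian. They generate $K$, because $U$ is birational onto its image by Lemma \ref{lem:veronese}. The last assertion follows from Theorem \ref{thm:regular}.
\end{proof}

\subsection{Kodaira Dimension and Rational Points}\label{sec:kodaira}

\begin{corollary}\label{cor:main}
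Let $d\geq2$ and $n\geq1$. Then $\cP_d(n)$ is rational over $\QQ$ if $n\leq d+1$, and of general type if $n\geq d+2$.
\end{corollary}
\begin{proof}
Rationality is due to Ingram (\cite[Theorem 4]{Ingram}), and we recall the parametrizations. For $2\leq n\leq d+1$, the points $x_2,\ldots,x_{n-1}$ and the coefficients of the quotient of $f$ on division by $\prod_i(z-x_i)$ identify $\cP_d(n)$ with an open subset of affine $(d-1)$-space. For $n=1$, a general pair has a unique conjugate whose marked point is $0$ and whose coefficient of $z^2$ is $1$.

Let $n\geq d+2$. For $d\geq3$, apply Theorem \ref{thm:birational}. For $d=2$, the space is birational to the $n$-th dynatomic curve of $z^2+c$, which has genus at least two for $n\geq4$ (\cite{Bousch}, \cite{Morton}).
\end{proof}

The Bombieri--Lang conjecture asserts that the rational points of a positive-dimensional variety of general type over a number field are not Zariski dense. The following is thus immediate.

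\begin{corollary}\label{cor:lang}
Assume the Bombieri--Lang conjecture. For every number field $F$, the set $\cP_d(n)(F)$ is Zariski dense if and only if $n\leq d+1$.
\end{corollary}

\begin{remark}
A variety with a dominant generically finite map to a variety of general type is of general type. Thus one may mark any further preperiodic points along with a cycle of period $n\geq d+2$. Every component of the resulting moduli space which dominates $\cP_d(n)$ is again of general type.
\end{remark}

\section{Examples}\label{sec:examples}

\subsection{The case $d=3$, $n=5$}

Five distinct points form a cycle of a polynomial of degree at most three exactly when
\[ \sum_{i\in\ZZ/5}\frac{x_{i+1}}{\prod_{j\neq i}(x_i-x_j)}=0. \]
Clearing denominators presents $\cP_3(5)$ as an open subset of a surface of degree seven in the space $\PP^3$ of nonconstant quintuples modulo affine maps. Since $5$ is prime, all the cubics $\Delta_J$ are admissible.

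Suppose that $x_1,\ldots,x_4$ have mutual distances $r<1$ and that $x_0$ has distance $1$ from them. Then $V_2=r$, $V_3=r^3$ and $T_3=H_3=r^2$. The inequality \eqref{eq:HT} alone would allow $\omega_{\Delta_J}$ a simple pole. However, the shift carries the Fekete set $I=\{x_0,x_1,x_2,x_3\}$ onto the four colliding points, so $H(\sigma I)=r^3<T_3$. This is case (a) of Proposition \ref{prop:dichotomy}.

\subsection{The case $d=3$, $n=6$}

Suppose that $|x_i-x_{i+3}|=r<1$ for all $i$ and that the other distances are $1$. This is the configuration of a cycle collapsing onto a cycle of period three. Here $V_2=1$ and $T_3=r$, and every Fekete set $I$ with four elements satisfies $H(\sigma I)=v(I)=r$. Thus (a) fails, and (b) holds with $\ell=3$. The polynomial $\Delta_{\{0,1,2\}}$ is not admissible, and it has absolute value $1$ at $x$. The difference $\Delta_{\{0,1,2\}}-\Delta_{\{3,4,5\}}$ is admissible and has absolute value at most $r$, which makes \eqref{eq:bound} strict.

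\begin{thebibliography}{BCE15}

\bibitem[Ben19]{Benedetto}
R.~L. Benedetto, \emph{Dynamics in one non-archimedean variable}, Graduate Studies in Mathematics 198, Amer. Math. Soc., 2019.

\bibitem[Bha97]{Bhargava}
M.~Bhargava, \emph{$P$-orderings and polynomial functions on arbitrary subsets of Dedekind rings}, J. Reine Angew. Math. \textbf{490} (1997), 101--127.

\bibitem[BCE15]{BCE}
J.~Blanc, J.~K. Canci, and N.~D. Elkies, \emph{Moduli spaces of quadratic rational maps with a marked periodic point of small order}, Int. Math. Res. Not. (2015); arXiv:1305.1054.

\bibitem[Bou92]{Bousch}
T.~Bousch, \emph{Sur quelques probl\`emes de dynamique holomorphe}, Ph.D. thesis, Universit\'e de Paris-Sud, Orsay, 1992.

\bibitem[BT14]{BT}
X.~Buff and Tan Lei, \emph{The quadratic dynatomic curves are smooth and irreducible}, Frontiers in complex dynamics, Princeton Univ. Press, 2014, 49--72.

\bibitem[Dia26]{Diaz}
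L.~Diaz, \emph{Moduli spaces of degree two rational maps with portraits up to six points}, arXiv:2606.20982.

\bibitem[DH93]{DoHu}
A.~Douady and J.~H. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. \textbf{171} (1993), 263--297.

\bibitem[DH22]{DH}
J.~R. Doyle and T.~Hyde, \emph{Polynomials with many rational preperiodic points}, arXiv:2201.11707.

\bibitem[DP20]{DP}
J.~R. Doyle and B.~Poonen, \emph{Gonality of dynatomic curves and strong uniform boundedness of preperiodic points}, Compos. Math. \textbf{156} (2020), 733--743.

\bibitem[DS20]{DS}
J.~R. Doyle and J.~H. Silverman, \emph{Moduli spaces for dynamical systems with portraits}, Illinois J. Math. \textbf{64} (2020), 375--465.

\bibitem[Eps99]{Epstein}
A.~Epstein, \emph{Infinitesimal Thurston rigidity and the Fatou--Shishikura inequality}, arXiv:math/9902158.

\bibitem[GP21]{GP}
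D.~Grinberg and F.~Petrov, \emph{A greedoid and a matroid inspired by Bhargava's $p$-orderings}, Electron. J. Combin. \textbf{28} (2021).

\bibitem[Har92]{Harris}
J.~Harris, \emph{Algebraic geometry: a first course}, Graduate Texts in Mathematics 133, Springer, 1992.

\bibitem[Ing12]{Ingram}
P.~Ingram, \emph{Cubic polynomials with periodic cycles of a specified multiplier}, J. Number Theory \textbf{132} (2012); numbering as in arXiv:0909.5408.

\bibitem[JX26]{JX}
Z.~Ji and J.~Xie, \emph{Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation}, arXiv:2607.12561.

\bibitem[Kap93]{Kapranov}
M.~M. Kapranov, \emph{Veronese curves and Grothendieck--Knudsen moduli space $\overline M_{0,n}$}, J. Algebraic Geom. \textbf{2} (1993), 239--262.

\bibitem[LS94]{LS}
E.~Lau and D.~Schleicher, \emph{Internal addresses in the Mandelbrot set and irreducibility of polynomials}, Stony Brook IMS preprint, 1994.

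\bibitem[Mor96]{Morton}
P.~Morton, \emph{On certain algebraic curves related to polynomial maps}, Compositio Math. \textbf{103} (1996), 319--350.

\bibitem[MS94]{MS}
P.~Morton and J.~H. Silverman, \emph{Rational periodic points of rational functions}, Int. Math. Res. Not. (1994), no.~2, 97--110.

\bibitem[MN15]{MN}
M.~Musta\c{t}\u{a} and J.~Nicaise, \emph{Weight functions on non-archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. \textbf{2} (2015), 365--404.

\bibitem[Tem16]{Temkin}
M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, Nonarchimedean and tropical geometry, Simons Symposia, Springer, 2016, 195--285.

\end{thebibliography}

\end{document}
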